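\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The strong Novikov conjecture for diffeomorphism groups]{Expanders, Kazhdan subgroups, and the strong Novikov conjecture for diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gong--Wu--Yu proved the rational strong Novikov conjecture for geometrically discrete groups of volume-preserving diffeomorphisms, and suggested that discreteness should not be needed. We prove that the Baum--Connes assembly map, with arbitrary coefficients, is injective for every countable group of $C^1$ diffeomorphisms of a closed manifold. The proof rests on two results about expanders. First, a group that contains an expander has a subgroup with Property (T) that contains an expander. Second, no group of $C^1$ diffeomorphisms of a closed manifold contains an expander. It also follows that the strong Novikov conjecture holds for all countable groups without infinite Kazhdan subgroups, and that Gromov's monster groups have no faithful $C^1$ action on any closed manifold.
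\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Connes}, Connes proved the homotopy invariance of the higher signatures associated to the Gelfand--Fuks classes of a group of diffeomorphisms. Gong, Wu and Yu \cite{GWY} obtained the rational strong Novikov conjecture, for all classes, for geometrically discrete groups of volume-preserving diffeomorphisms. They expressed the hope that it could be proved for every countable group of such diffeomorphisms. Gong--Wu--Xie--Yu \cite{GWXY} removed the invariant volume. The discreteness hypothesis was then relaxed by Tian--Yu \cite{TY}, using coarse embeddings into Banach spaces, and by Deng--Tian \cite{DT}, using higher derivatives.

The purpose of this article is to remove all such hypotheses. For a countable group $\Gamma$ and a separable $\Gamma$-$C^*$-algebra $B$, we denote the Baum--Connes assembly map by
\[
\mathrm{BC}_B: KK^\Gamma_*(\underline{E}\Gamma,B)\longrightarrow K_*(B\rtimes_{\rm r}\Gamma).
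\]

\begin{thm}\label{main}
Let $M$ be a closed smooth manifold and let $\Gamma$ be a countable subgroup of $\Diff^1(M)$, with the discrete topology. Then $\mathrm{BC}_B$ is injective for every separable $\Gamma$-$C^*$-algebra $B$. In particular, the higher index map $K_*(B\Gamma)\to K_*(C^*_{\rm r}\Gamma)$ is rationally injective.
\end{thm}

Thus the higher signatures of a closed oriented manifold with fundamental group $\Gamma$ are homotopy invariant, and its higher $\widehat A$-genera vanish if it is spin and has positive scalar curvature. Some hypothesis on $\Gamma$ is necessary in Theorem \ref{main}: the recent preprint \cite{OpenAI} constructs a finitely generated torsion-free group for which $\mathrm{BC}_{\mathbb C}$ is not rationally injective.

It is unknown whether countable groups of diffeomorphisms, even of the circle, coarsely embed into Hilbert space \cite{Yu}, and we do not settle this. We use a weaker property. All measures on countable groups in this paper are finitely supported, and $\|\mu\|_\infty$ denotes the largest atom of $\mu$.

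\begin{defn}\label{def:conc}
Let $\Gamma$ be a countable group with a proper left-invariant metric $d$. A sequence $(\mu_n)$ of probability measures on $\Gamma$ is \emph{concentrated} if for every $c>0$ there is $R$ such that, for all $n$ and all $A,A'\subseteq\Gamma$,
\[
\mu_n(A)\geq c,\quad \mu_n(A')\geq c\quad\Longrightarrow\quad d(A,A')\leq R.
\]
We say that $\Gamma$ \emph{contains an expander} if it carries a concentrated sequence with $\|\mu_n\|_\infty\to0$.
\end{defn}

This does not depend on $d$. If $(X_n)$ is a sequence of expander graphs and $f_n:X_n\to\Gamma$ are uniformly Lipschitz maps, then the images of the uniform measures are concentrated. So a group into which an expander embeds coarsely, or weakly in the sense of Gromov \cite{Gromov}, contains an expander in our sense.

The geometric content of Theorem \ref{main} is the following.

\begin{thm}\label{thm:diff}
For a closed smooth manifold $M$, no countable subgroup of $\Diff^1(M)$ contains an expander.
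\end{thm}

Its proof uses a general structure theorem. Gromov \cite{Gromov} and Silberman \cite{Silberman} showed that the groups obtained from \emph{random} labellings of suitable expanders have Property (T). We show that Property (T) is present however the expander is placed in the group.

\begin{thm}\label{thm:T}
If a countable group contains an expander, then it has a subgroup with Property (T) that contains an expander.
\end{thm}

The passage to $K$-theory is provided by the next statement.

\begin{prop}\label{prop:criterion}
If a countable group $\Gamma$ contains no expander, then $\mathrm{BC}_B$ is injective for every separable $\Gamma$-$C^*$-algebra $B$.
\end{prop}

\begin{cor}\label{cor:T}
Let $\Gamma$ be a countable group all of whose subgroups with Property (T) coarsely embed into Hilbert space. Then $\mathrm{BC}_B$ is injective for every $B$. In particular, this holds if $\Gamma$ has no infinite subgroup with Property (T).
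\end{cor}

We now describe the proofs. From an expander in $\Gamma$ we form a limit probability space $X$ with a reversible random walk. The Poincar\'e inequality shows that an almost equivariant map from $X$ to any orthogonal representation of $\Gamma$ is close to an equivariant one. We call the equivariant maps \emph{sections}. The central step is to show that the sections of a representation are governed by a locally compact group. The Gleason--Yamabe theorem and the theorem of Guentner--Higson--Weinberger on linear groups \cite{GHW} then allow us to approximate every section by sections with countably many values. Theorem \ref{thm:T} follows by a diagonal argument. The appearance of a Lie group here is analogous to Hrushovski's Lie model theorem \cite{Hrushovski}, which we do not use.

If $\Gamma$ acts on $M$, the expander gives a section of the frame bundle. Small bumps placed along this section are almost equivariant in $L^2(M)$. This is in the spirit of Zimmer's work on actions of Kazhdan groups \cite{Zimmer}. Combining the approximation theorem with an inequality for the angles of a triangle, we find a point of $M$ whose stabilizer contains an expander. This contradicts Theorem \ref{thm:T} and Thurston's stability theorem.

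The proof of Proposition \ref{prop:criterion} follows the scheme of \cite{KY,GWY,TY}: one constructs a proper coefficient algebra and a Bott element, and shows that the Bott map is injective by restricting to finite-dimensional subspaces. In place of a Banach space or a Hilbert--Hadamard space, we use the affine span of $\Gamma$ with a Euclidean norm that varies from point to point.

The paper is organized as follows. Section 2 contains elementary facts on expanding measures. In Section 3 we introduce sections over the limit space. In Section 4 we construct the locally compact model and prove Theorem \ref{thm:T}. In Section 5 we prove Theorem \ref{thm:diff}. In Section 6 we construct the proper algebra and its Bott element, and in Section 7 we show that the Bott map is injective. The main theorem is proved in Section 8. Section 9 records the facts from $KK$-theory that we use. In Section 10 we give an application to groups that do not act on manifolds.

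\section{Expanding measures on groups}

Concentration is preserved by passing to subsequences, by left translations, by conditioning on sets whose measures are bounded below, and by pushing forward under a homomorphism. A group contains no expander if and only if every concentrated sequence satisfies $\inf_n\|\mu_n\|_\infty>0$.

Let $S\subseteq\Gamma$ be a finite symmetric set containing $e$, and let $\mu$ be a probability measure on $\Gamma$. An \emph{edge} is a pair $\{a,b\}$ of distinct points with $a^{-1}b\in S$. Its \emph{weight} is $\min\{\mu(a),\mu(b)\}$.

\begin{defn}
Let $h>0$. The measure $\mu$ is \emph{$(S,h)$-expanding} if, whenever $\mu(A)\leq\frac12$, the edges leaving $A$ have total weight at least $h\mu(A)$.
\end{defn}

Define a random pair $(x,g)\in\Gamma\times S$ by requiring that $x$ has law $\mu$ and that
\[
\PP(x=a,\ g=s)=|S|^{-1}\min\{\mu(a),\mu(as)\}\qquad(s\neq e).
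\]
Then $(xg,g^{-1})$ has the same law as $(x,g)$. If $\mu$ is $(S,h)$-expanding, Cheeger's inequality for reversible Markov chains \cite[Chapter 13]{LP} gives, for every map $F$ from $\Gamma$ to a Hilbert space,
\begin{equation}\label{eq:poincare}
\Var F(x)\leq K\,\E\|F(x)-F(xg)\|^2,\qquad K=|S|^2/h^2 .
\end{equation}

The next two lemmas are a weighted form of the standard decomposition of a graph into expanders; compare \cite{KLVZ}.

\begin{lem}\label{lem:decomp}
Let $0<\epsilon<1$ and $h=\epsilon/(1+\log_2(1/\epsilon))$. For every probability measure $\mu$ on $\Gamma$, there are a partition of its support into sets $A_i$ and a set $Z$ with $\mu(Z)\leq\epsilon$ such that
\begin{itemize}
\item[(1)] no edge joins $A_i\setminus Z$ to $A_j\setminus Z$ for $i\neq j$; and
\item[(2)] either $\mu(A_i)\leq\epsilon$, or $\mu(\,\cdot\mid A_i)$ is $(S,h)$-expanding.
\end{itemize}
\end{lem}
\begin{proof}
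Start with a single piece. If a piece violates (2), split it into two parts so that the edges between them weigh less than $h$ times the measure of the lighter part. This process terminates. A point lies in the lighter part at most $1+\log_2(1/\epsilon)$ times, so the edges between different final pieces have total weight at most $\epsilon$. Let $Z$ consist of a lighter endpoint of each of these edges.
\end{proof}

\begin{lem}\label{lem:conc}
For fixed $S$ and $h$, every sequence of $(S,h)$-expanding measures is concentrated. Conversely, if $(\mu_n)$ is concentrated, there are $S$, $h$ and sets $A_n$ such that $\mu_n(A_n)\geq\frac1{10}$ and $\mu_n(\,\cdot\mid A_n)$ is $(S,h)$-expanding.
\end{lem}
\begin{proof}
If $\mu(A),\mu(A')\geq c$, then \eqref{eq:poincare} for $F=d(\cdot,A)$ gives $c^2d(A,A')^2\leq K\max_{s\in S}d(e,s)^2$.

Conversely, let $R$ correspond to $c=\frac1{10}$ in Definition \ref{def:conc}. Apply Lemma \ref{lem:decomp} with $\epsilon=\frac1{10}$ and with $S$ the ball of radius $R$. If all pieces had measure at most $\frac1{10}$, we could group the sets $A_i\setminus Z$ into two sets of measure at least $\frac1{10}$ at distance greater than $R$. So some piece has measure greater than $\frac1{10}$, and it is expanding.
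\end{proof}

\begin{lem}\label{lem:perm}
A countable group that coarsely embeds into Hilbert space contains no expander. The class of countable groups that contain no expander is closed under subgroups and extensions. It includes all countable subgroups of $\mathrm{GL}(k,\R)$ and of connected Lie groups.
\end{lem}
\begin{proof}
If $F$ is a coarse embedding, \eqref{eq:poincare} shows that an $(S,h)$-expanding measure gives mass at least $\frac12$ to a ball whose radius depends only on $F$, $S$ and $h$. With Lemma \ref{lem:conc}, this proves the first assertion.

Closure under subgroups is clear. Suppose that $N$ and $\Gamma/N$ contain no expander, and let $(\mu_n)$ be concentrated on $\Gamma$. Pushing forward to $\Gamma/N$, we find cosets $a_nN$ whose measures are bounded below. Conditioning on them and translating to $N$, we find atoms whose measures are bounded below.

Countable linear groups coarsely embed into Hilbert space \cite{GHW}, as do countable abelian groups. The kernel of the adjoint representation of a connected Lie group is abelian. This gives the last assertion.
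\end{proof}

\section{Sections over the limit space}

In Sections 3--5 we assume that $\Gamma$ contains an expander. By Lemma \ref{lem:conc}, we may fix $(S,h)$-expanding measures $\mu_n$ with $\|\mu_n\|_\infty\to0$. A \emph{representation} will mean an orthogonal representation on a separable real Hilbert space. For signed measures, $\|\cdot\|$ is the total variation norm.

\subsection{The limit space}

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$, and the phrase ``for most $n$'', refer to this ultrafilter. Let $X$ be the ultrapower of the set $\Gamma$, with points $x=(x_n)$, and let $\mu$ be the Loeb measure on $X$ determined by $(\mu_n)$. We use three standard properties of it (see \cite{ES}):
\begin{itemize}
\item an internal set $\prod A_n$ has measure $\lim\mu_n(A_n)$;
\item every measurable set agrees almost everywhere with an internal set;
\item the limit of a uniformly bounded sequence of functions on $\Gamma$ is measurable, and its integral is the limit of the integrals.
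\end{itemize}

The group $\Gamma$ acts on $X$ on the right. The random pairs of Section 2 yield a random pair $(x,g)\in X\times S$ such that $x$ has law $\mu$ and $(xg,g^{-1})$ has the same law as $(x,g)$.

\begin{defn}
A \emph{section} of a standard Borel $\Gamma$-space $T$ is a measurable map $\xi:X\to T$ such that $\xi(xg)=g^{-1}\xi(x)$ almost surely. It is a \emph{Hilbert section} if $T$ is a representation, and a \emph{discrete section} if $T$ is countable.
\end{defn}

For a representation $(\pi,\HH)$ and $v\in L^2(X,\HH)$, put
\[
\mathcal E(v)=\E\|v(x)-\pi(g)v(xg)\|^2 .
\]

\begin{prop}\label{prop:gap}
Let $(\pi,\HH)$ be a representation.
\begin{itemize}
\item[(1)] For every bounded sequence $(\eta_n)$ in $\HH$, the weak limit $\xi(x)=\lim\pi(x_n)^{-1}\eta_n$ is a section.
\item[(2)] For $v\in L^2(X,\HH)$ and $\epsilon>0$, there is a bounded sequence $(\eta_n)$ such that
\[
\E\lim\|v(x)-\pi(x_n)^{-1}\eta_n\|^2\leq K\mathcal E(v)+\epsilon .
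\]
\item[(3)] For $v\in L^2(X,\HH)$, there is a section $\xi$ with $\E\|v(x)-\xi(x)\|^2\leq K\mathcal E(v)$.
\end{itemize}
\end{prop}
\begin{proof}
In (1), the map $\xi$ is weakly measurable, hence measurable, and it is clearly equivariant.

For (2), we may assume by approximation that $v=\lim v_n$, where the maps $v_n:\Gamma\to\HH$ take values in a fixed finite set. Apply \eqref{eq:poincare} to $\mu_n$ and $F(a)=\pi(a)v_n(a)$, let $\eta_n$ be the mean of $F$, and pass to the limit.

Finally, (3) follows from (1) and (2), since the norm is weakly lower semicontinuous and the sections in $L^2(X,\HH)$ form a closed subspace.
\end{proof}

For a trivial representation, (2) says that \eqref{eq:poincare} holds on $X$. In particular, a measurable map $F$ to a standard Borel space with $F(xg)=F(x)$ almost surely is almost surely constant. We refer to this as \emph{ergodicity}. It implies that a section whose law has an atom takes almost all its values in the orbit of that atom, and so is discrete.

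If $m$ is a quasi-invariant probability measure on a standard Borel $\Gamma$-space $T$, then $\Gamma$ acts on $L^2(T,m)$ by the Koopman representation. The map $w\mapsto w^2m$ is equivariant.

\begin{lem}\label{lem:koopman}
Let $x\mapsto\beta_x$ be a measurable family of probability measures on $T$ with $\beta_x\ll m$. There is a section $w$ of $L^2(T,m)$ such that
\[
\E\Big\|\sqrt{d\beta_x/dm}-w(x)\Big\|^2\leq K\,\E\|\beta_x-g\beta_{xg}\| .
\]
\end{lem}
\begin{proof}
Use Proposition \ref{prop:gap}(3) and the inequality $|\sqrt a-\sqrt b|^2\leq|a-b|$.
\end{proof}

Discrete sections correspond to subgroups. We call a section $\zeta$ of $\Gamma/\Lambda$ \emph{based} if $\mu\{\zeta=\Lambda\}>0$. Every discrete section is of this form, with $\Lambda$ the stabilizer of an atom.

\begin{lem}\label{lem:discrete}
Let $\zeta$ be a based section of $\Gamma/\Lambda$.
\begin{itemize}
\item[(1)] The group $\Lambda$ contains an expander.
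\item[(2)] If $\Lambda'$ is normal in $\Lambda$ and $\Lambda/\Lambda'$ contains no expander, then $\zeta$ lifts to a based section of $\Gamma/\Lambda'$.
\item[(3)] The section $\zeta$ lifts to a based section of $\Gamma/\Lambda'$ for some finitely generated $\Lambda'\leq\Lambda$.
\end{itemize}
\end{lem}
\begin{proof}
Apply Proposition \ref{prop:gap}(2) to the section $\delta_{\zeta(x)}$ of $\ell^2(\Gamma/\Lambda)$. We obtain $(\eta_n)$ such that $\lim\|\delta_{x_n\zeta(x)}-\eta_n\|<\frac12$ on a set of positive measure. At most one coset $a_n\Lambda$ satisfies $\|\delta_{a_n\Lambda}-\eta_n\|<\frac12$. Hence the set of $x$ such that
\begin{equation}\label{eq:internal}
\zeta(x)=x_n^{-1}a_n\Lambda\quad\text{for most }n
\end{equation}
has positive measure. By ergodicity it has full measure. Thus $\lim\mu_n(a_n\Lambda)>0$.

Condition $\mu_n$ on $a_n\Lambda$ and translate by $a_n^{-1}$. Along a set of indices belonging to the ultrafilter, this gives a concentrated sequence $(\mu_n')$ on $\Lambda$ with $\|\mu'_n\|_\infty\to0$. This proves (1).

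For (2) and (3), it suffices to find cosets $b_n\Lambda'\subseteq a_n\Lambda$ with $\lim\mu_n(b_n\Lambda')>0$. Indeed, the set of $x$ for which $x_n^{-1}b_n\Lambda'$ takes a single value $\zeta'(x)$ for most $n$ is then invariant and of positive measure. So it has full measure, and $\zeta'$ lifts $\zeta$ by \eqref{eq:internal}.

In (2), such cosets are found by pushing $\mu'_n$ forward to $\Lambda/\Lambda'$. For (3), apply Lemma \ref{lem:conc} to $(\mu_n')$. It gives a finite set $S'\subseteq\Lambda$ and $(S',h')$-expanding conditional measures. Each of them is supported on one left coset of $\Lambda'=\langle S'\rangle$.
\end{proof}

\subsection{Observations}

Let $\ZZ$ be the $\sigma$-algebra on $X$ generated by the null sets and all Hilbert sections. Discrete sections are $\ZZ$-measurable, since a countable $\Gamma$-set $T$ embeds in $\ell^2(T)$. For $s\in S$, define the function $p_s=\PP(g=s\mid\ZZ)$ on $X$.

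\begin{defn}
An \emph{observation} consists of a measure-preserving action of $\Gamma$ on a $\sigma$-finite standard measure space $\Omega$, and a $\ZZ$-measurable section $x\mapsto q_x$ of the space of probability densities on $\Omega$. Given $(x,g)$, draw $\omega\in\Omega$ with density $q_x$. The \emph{defect} of the observation is
\[
\delta=\sum_{s\in S}\E\big|\,p_s(x)-\E[p_s(x)\mid\omega]\,\big| .
\]
Given $(x,g,\omega)$, draw $y,z\in X$ independently from the conditional law of $x$ given $\omega$, which has density proportional to $x'\mapsto q_{x'}(\omega)$ with respect to $\mu$. We call $y$ and $z$ the \emph{resampled points}.
\end{defn}

The triple $(x,y,z)$ is exchangeable, and its law is absolutely continuous with respect to $\mu\otimes\mu\otimes\mu$. The point of the next lemma is that the bound does not depend on $\xi$.

\begin{lem}\label{lem:resample}
Fix an observation with defect $\delta$. Let $\xi$ be a $\ZZ$-measurable section, and let $\beta_x$ be the conditional law of $\xi(y)$ given $x$. Then $\beta_x\ll\xi_*\mu$ and
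\[
\E\|\beta_x-g\beta_{xg}\|\leq2\delta .
\]
\end{lem}
\begin{proof}
The first assertion is clear. Let $\alpha_\omega$ and $\alpha_{\omega,g}$ be the conditional laws of $\xi(x)$ given $\omega$ and given $(\omega,g)$. Then
\[
\E\|\alpha_{\omega,g}-\alpha_\omega\|=\sum_{s\in S}\E\big|\,\PP(g=s\mid\xi(x),\omega)-\PP(g=s\mid\omega)\,\big| .
\]
Indeed, both sides equal the distance from the law of $(\omega,g,\xi(x))$ to the law obtained by making $g$ and $\xi(x)$ conditionally independent given $\omega$. Since $q$ is $\ZZ$-measurable, we have $\PP(g=s\mid\ZZ,\omega)=p_s(x)$. Since $\xi$ is $\ZZ$-measurable, Jensen's inequality now bounds the right side by $\delta$.

The triple $(xg,g^{-1},g^{-1}\omega)$ has the same law as $(x,g,\omega)$. Therefore $\alpha_{\omega,g}=g\,\alpha_{g^{-1}\omega,g^{-1}}$ almost surely, and $\E\|\alpha_{g^{-1}\omega,g^{-1}}-\alpha_{g^{-1}\omega}\|\leq\delta$. It follows that $\E\|\alpha_\omega-g\alpha_{g^{-1}\omega}\|\leq2\delta$. The conditional expectations of $\alpha_\omega$ and $g\alpha_{g^{-1}\omega}$ given $(x,g)$ are $\beta_x$ and $g\beta_{xg}$. This proves the lemma.
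\end{proof}

\begin{lem}\label{lem:gauss}
There are observations with arbitrarily small defect.
\end{lem}
\begin{proof}
The functions $p_s$ are measurable with respect to countably many Hilbert sections. Each of these has constant norm by ergodicity. Taking a weighted direct sum, we may assume that all $p_s$ are functions of one section $\xi_0$ of a representation $\HH_0$.

Let $\Omega$ be the Gaussian probability space of $\HH_0$, with its measure-preserving action and its isonormal process $W$. For $t>0$, put
\[
q_x=\exp\Big(tW(\xi_0(x))-\tfrac12t^2\|\xi_0(x)\|^2\Big).
\]
This is an observation. For a unit vector $e_0\in\HH_0$, the difference $t^{-1}W(e_0)(\omega)-\langle\xi_0(x),e_0\rangle$ is a centered Gaussian variable of variance $t^{-2}$. Each $p_s$ is an $L^1$-limit of bounded uniformly continuous functions of finitely many coordinates of $\xi_0$. So the $L^1$-distance from $p_s(x)$ to the functions of $\omega$ tends to zero as $t\to\infty$, and so does the defect.
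\end{proof}

\section{Locally compact models and Kazhdan subgroups}

In this section we fix an observation with $2K\delta\leq\frac1{10}$, and $y$ denotes the resampled point.

\begin{lem}\label{lem:hit}
Let $\xi$ be a $\ZZ$-measurable section of $T$, and let $m$ be a probability measure equivalent to $\sum_{\gamma\in\Gamma}\gamma\xi_*\mu$. There is a section $w$ of $L^2(T,m)$ such that, with probability at least $\frac9{10}$, the function $w(x)$ does not vanish at $\xi(y)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:koopman} to the measures $\beta_x$ of Lemma \ref{lem:resample}, and note that $\beta_x\{w(x)=0\}\leq\|\sqrt{d\beta_x/dm}-w(x)\|^2$.
\end{proof}

\subsection{The span of the sections}

Fix a representation $(\pi,\HH)$, and let $\KK\subseteq L^2(X,\HH)$ be the Hilbert space of all its sections. Let $(\xi_i)$ be an orthonormal basis of $\KK$. By ergodicity, $\langle\xi_i(x),\xi_j(x)\rangle=\delta_{ij}$ almost surely. Hence $\sum_i\E\langle\xi_i(x),\eta\rangle^2\leq\|\eta\|^2$ for every $\eta\in\HH$. As $\HH$ is separable, the basis is countable.

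Let $T$ be the Polish space of linear isometric embeddings $\KK\to\HH$, with the strong topology. Define
\[
u(x)\in T,\qquad u(x)\xi_i=\xi_i(x),\qquad V_x=u(x)\KK .
\]
Then $u$ is a $\ZZ$-measurable section of $T$, and $\xi(x)=u(x)\xi$ almost surely for every $\xi\in\KK$. We identify closed subspaces with their projections, so that $x\mapsto V_x$ is also a section.

\begin{lem}\label{lem:carried}
If $x\mapsto\nu_x$ is a section of the space of finite Borel measures on $\HH$, then $\nu_x$ is carried by $V_x$ almost surely.
\end{lem}
\begin{proof}
Let $Q_x$ be the projection onto $V_x^\perp$, and consider the positive trace class operator
\[
C_x=\int_{\HH}\frac{\langle\,\cdot\,,Q_x\eta\rangle\,Q_x\eta}{1+\|\eta\|^2}\,d\nu_x(\eta).
\]
This is a section of the conjugation representation on the Hilbert--Schmidt operators. Its operator norm is a constant $\tau$, and we must show that $\tau=0$.

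Suppose that $\tau>0$. By Proposition \ref{prop:gap}(2), there are operators $C_n$ such that $\lim\|C_x-\pi(x_n)^{-1}C_n\pi(x_n)\|<\tau/4$ on a set of positive measure. For most $n$, there is then a unit vector $\eta_n$ with $\|C_n\eta_n\|\geq3\tau/4$. On the same set, $\lim\|C_x\pi(x_n)^{-1}\eta_n\|\geq\tau/2$. Let $\xi$ be the section defined by $(\eta_n)$ in Proposition \ref{prop:gap}(1). Since $C_x$ is compact, $C_x\xi(x)\neq0$ on this set. But $\xi(x)\in V_x$ and $C_xV_x=0$ almost surely. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:atomic}
For every representation, $\PP(V_x=V_y)\geq\frac8{10}$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:hit} to $u$. The measures $w(x)^2m$ on $T$ form a section. Push them forward by the evaluation maps $v\mapsto v\xi_i$ and apply Lemma \ref{lem:carried}. It follows that $m$-almost every $v$ at which $w(x)$ does not vanish has range in $V_x$. The conditional law of $u(y)$ given $x$ is absolutely continuous with respect to $m$. Therefore $\PP(V_y\subseteq V_x)\geq\frac9{10}$. The lemma follows by exchanging $x$ and $y$.
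\end{proof}

\subsection{The locally compact model}

The orthogonal group $O(\KK)$, with the strong topology, acts freely on $T$ on the right. This action commutes with that of $\Gamma$. Two embeddings lie in the same orbit exactly when they have the same range.

\begin{prop}\label{prop:model}
For every neighborhood $U$ of the identity in $O(\KK)$, there is a compact subgroup $N\subseteq U$ such that $x\mapsto u(x)N$ is a discrete section.
\end{prop}
\begin{proof}
Let $m$ be a probability measure on $T$ equivalent to $\sum_\gamma\gamma u_*\mu$. Let $(w_i)$ be an orthonormal basis of the space of sections of $L^2(T,m)$, and let $W_x$ be the closed span of the vectors $w_i(x)$. The measures
\[
\nu_x=\sum_i2^{-i}w_i(x)^2\,m
\]
form a section, and the measure class of $\nu_x$ depends only on $W_x$. By ergodicity, the finite measure
\[
\theta(D)=\nu_x\big(u(x)D\big),\qquad D\subseteq O(\KK)\ \text{Borel},
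\]
is almost surely independent of $x$. Let
\[
L=\{a\in O(\KK)\mid a\theta\text{ is equivalent to }\theta\}.
\]
This is a subgroup. It is Borel, because equivalence of measures is a Borel relation \cite[\S17]{Kechris}.

Suppose that $V_x=V_y$ and $W_x=W_y$. Then $u(y)=u(x)a$ for some $a\in O(\KK)$. The measures $u(x)\theta$ and $u(y)\theta$ are the restrictions of the equivalent measures $\nu_x$ and $\nu_y$ to the same orbit. Hence $a\in L$. Applying Lemma \ref{lem:atomic} to $\HH$ and to $L^2(T,m)$, we get
\begin{equation}\label{eq:coset}
\PP\big(u(y)\in u(x)L\big)\geq\tfrac6{10}.
\end{equation}
Thus $u(x)$ lies in a single $L$-orbit with positive probability. By ergodicity, $x\mapsto u(x)L$ is a discrete section.

By Lemma \ref{lem:hit}, the density $d\nu_x/dm$ is positive at $u(y)$ with probability at least $\frac9{10}$. This event meets the event in \eqref{eq:coset} with positive probability, and the conditional law of $u(y)$ given $x$ is absolutely continuous with respect to $m$. Therefore $\theta(L)=\nu_x(u(x)L)>0$.

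So the standard Borel group $L$ carries the nonzero left quasi-invariant finite measure $\theta|_L$. By the Mackey--Weil theorem \cite[Theorem 7.1]{Mackey}, its Borel structure comes from a locally compact second countable group topology. The inclusion $L\to O(\KK)$ is a Borel homomorphism of Polish groups, hence continuous \cite[9.10]{Kechris}. By the Gleason--Yamabe theorem \cite{MZ}, there are an open subgroup $L'\leq L$ and a compact normal subgroup $N$ of $L'$ such that $N\subseteq U$ and $L'/N$ is a connected Lie group.

Since $L/L'$ is countable, $u(x)L'$ is a discrete section. Let $vL'$ be an atom, with stabilizer $\Lambda$. The formula $\pi(\gamma)v=v\,\varphi(\gamma)$ defines a homomorphism $\varphi:\Lambda\to L'$. The stabilizer of $vN$ is $\Lambda'=\varphi^{-1}(N)$, and $\Lambda/\Lambda'$ embeds in $L'/N$. By Lemmas \ref{lem:perm} and \ref{lem:discrete}(2), there is a section $\zeta$ with values in the orbit of $vN$ such that $\zeta(x)\subseteq u(x)L'$. Write $\zeta(x)=u(x)a_xN$ with $a_xN\in L'/N$. Since $\zeta$ and $u$ are both sections, ergodicity shows that $a_xN$ is a constant $aN$. Hence $u(x)N=\zeta(x)a^{-1}$ takes countably many values.
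\end{proof}

\begin{cor}\label{cor:generated}
Modulo null sets, $\ZZ$ is generated by the discrete sections.
\end{cor}
\begin{proof}
Given a Hilbert section $\xi\in\KK$ and $\epsilon>0$, take $U=\{a\mid\|a\xi-\xi\|<\epsilon\}$. The discrete section $u(x)N$ determines $\xi(x)=u(x)\xi$ up to an error of $\epsilon$.
\end{proof}

\subsection{Kazhdan subgroups}

We use the theorem of Bekka and Valette \cite{BV}: a countable group has Property (T) if each of its unitary representations with almost invariant vectors has a nonzero finite-dimensional subrepresentation. By the Peter--Weyl theorem, a countable group without Property (T) therefore has a representation with almost invariant vectors in which no nonzero vector has a precompact orbit.

\begin{proof}[Proof of Theorem \ref{thm:T}]
Choose such a representation $\sigma_\Lambda$ for every finitely generated subgroup $\Lambda\leq\Gamma$ without Property (T). There are only countably many such subgroups, so
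\[
\pi=\bigoplus_\Lambda\operatorname{Ind}_\Lambda^\Gamma\sigma_\Lambda
\]
is separable. Apply Proposition \ref{prop:model} to $\pi$, and let $vN$ be an atom of $u(x)N$. By Lemma \ref{lem:discrete}(3), the section $u(x)N$ lifts to a based section $\zeta$ of $\Gamma/\Lambda$, where $\Lambda$ is a finitely generated subgroup of the stabilizer of $vN$. By Lemma \ref{lem:discrete}(1), $\Lambda$ contains an expander. We claim that it has Property (T).

Since $\pi(\Lambda)v\subseteq vN$ and $N$ is compact, every vector of $v\KK$ has a precompact $\Lambda$-orbit. Moreover, $V_x=v\KK$ whenever $\zeta(x)=\Lambda$.

Suppose that $\Lambda$ does not have Property (T). Then $\pi$ contains $\operatorname{Ind}_\Lambda^\Gamma\sigma_\Lambda=\bigoplus_{c\in\Gamma/\Lambda}\HH_c$, where $\Lambda$ acts on $\HH_\Lambda$ by $\sigma_\Lambda$. Choose representatives $t(c)\in c$ and almost invariant unit vectors $\eta_k\in\HH_\Lambda$. Put $v_k(x)=\pi(t(\zeta(x)))\eta_k\in\HH_{\zeta(x)}$. Then
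\[
\mathcal E(v_k)=\E\Big\|\eta_k-\sigma_\Lambda\big(t(\zeta(x))^{-1}g\,t(\zeta(xg))\big)\eta_k\Big\|^2\longrightarrow0
\]
by dominated convergence. By Proposition \ref{prop:gap}(3), some section is at $L^2$-distance less than $1$ from some $v_k$. Its pointwise projection $\xi(x)$ onto $\HH_{\zeta(x)}$ is a nonzero section, and so has constant positive norm. For almost every $x$ with $\zeta(x)=\Lambda$, the vector $\xi(x)$ is thus a nonzero element of $\HH_\Lambda\cap v\KK$. Its orbit is precompact, contrary to the choice of $\sigma_\Lambda$.
\end{proof}

\section{Expanders and diffeomorphism groups}

We keep the notation of Section 3. Suppose that $\Gamma$ acts by $C^1$ diffeomorphisms on a closed connected manifold $M$ of dimension $k\geq1$. Embed $M$ smoothly in some $\R^l$ and give it the induced metric. A \emph{frame} is a pair $(p,A)$, where $p\in M$ and $A:\R^k\to T_pM\subseteq\R^l$ is a linear isomorphism. The group acts on the frame bundle by $\gamma(p,A)=(\gamma p,D_p\gamma\circ A)$.

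\subsection{A section of the frame bundle}

\begin{lem}\label{lem:frame}
The frame bundle has a section $x\mapsto(p(x),A(x))$.
\end{lem}
\begin{proof}
Fix $o\in M$, and let $\mathcal P$ be the symmetric space of inner products on $T_oM$. There is a coarse embedding $\iota$ of $\mathcal P$ into Hilbert space; see \cite[\S12.2]{TY}. For $a\in\Gamma$, define $\mathsf g_a\in\mathcal P$ by $\mathsf g_a(v,v)=|D_o(a^{-1})v|^2$. Since $M$ is compact and $S$ is finite, the distance from $\mathsf g_a$ to $\mathsf g_{as}$ is bounded uniformly in $a\in\Gamma$ and $s\in S$. By \eqref{eq:poincare}, there are $a_n\in\Gamma$ such that
\[
\sup_n\int_\Gamma\|\iota(\mathsf g_a)-\iota(\mathsf g_{a_n})\|^2\,d\mu_n(a)<\infty .
\]
Let $A_n$ be a $\mathsf g_{a_n}$-orthonormal frame at $o$. A bound on the distance from $\mathsf g_a$ to $\mathsf g_{a_n}$ confines $a^{-1}(o,A_n)$ to a compact set of frames. So the laws of $a^{-1}(o,A_n)$ under $\mu_n$ are uniformly tight. Hence $\lim x_n^{-1}(o,A_n)$ exists for almost every $x$, and it is a section.
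\end{proof}

\begin{lem}\label{lem:frameZ}
The maps $p$ and $A$ are $\ZZ$-measurable.
\end{lem}
\begin{proof}
Fix $v_0\in\R^k$ and $\epsilon>0$. Let $\phi$ be a continuous probability density on $\R^k$ supported in the ball $B(v_0,\epsilon)$. Let $\beta^r(p,A)$ be the image of $\phi\,dv$ under $v\mapsto\exp_p(rAv)$. If $r\|A\|(|v_0|+\epsilon)$ is not smaller than the injectivity radius, use instead the normalized volume $\mathrm{vol}$.

For a fixed frame and a fixed $\gamma\in\Gamma$, the maps
\[
v\longmapsto(r\,D_p\gamma\circ A)^{-1}\exp_{\gamma p}^{-1}\big(\gamma\exp_p(rAv)\big)
\]
converge to the identity in the $C^1$ topology on compact sets as $r\to0$. Hence $\|\gamma\beta^r(p,A)-\beta^r(\gamma(p,A))\|\to0$. By dominated convergence and Lemma \ref{lem:koopman}, there are sections $w_r$ of $L^2(M,\mathrm{vol})$ such that
\[
\big\|w_r(x)^2\,\mathrm{vol}-\beta^r(p(x),A(x))\big\|\longrightarrow0\quad\text{in probability}.
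\]

Let $c_r(x)\in\R^l$ be the vector of lower medians of the coordinate functions with respect to $w_r(x)^2\,\mathrm{vol}$. It is $\ZZ$-measurable. With probability tending to one, more than half of this measure lies within distance $2r\epsilon\|A(x)\|$ of $p(x)+rA(x)v_0$, and then
\[
\big|c_r(x)-p(x)-rA(x)v_0\big|_\infty\leq2r\epsilon\|A(x)\| .
\]
Letting $r\to0$ shows that $p$ is $\ZZ$-measurable. So $(c_r-p)/r$ is $\ZZ$-measurable. Letting $r\to0$ and then $\epsilon\to0$ shows that $Av_0$ is $\ZZ$-measurable.
\end{proof}

\subsection{Existence of an atom}

\begin{prop}\label{prop:atom}
The law of $p$ has an atom.
\end{prop}
\begin{proof}
Suppose not. A finite product of discrete sections is discrete. By Corollary \ref{cor:generated} and Lemma \ref{lem:frameZ}, there are therefore discrete sections $\zeta_j$, each a function of the next, such that $p$, $A$ and all $p_s$ are measurable with respect to the sequence $(\zeta_j)$.

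Consider the observation $\omega=\zeta_j(x)$, with counting measure on the target. Let $\delta_j$ be its defect and let $y,z$ be its resampled points. By the martingale convergence theorem, as $j\to\infty$ we have $\delta_j\to0$ and
\begin{equation}\label{eq:close}
p(y)-p(x)\to0,\qquad A(y)-A(x)\to0\qquad\text{in probability}.
\end{equation}
The same holds for $z$. Since the law of $p$ has no atom, the points $p(x),p(y),p(z)$ are almost surely distinct.

Let $A^+=(A^{\mathsf T}A)^{-1}A^{\mathsf T}:\R^l\to\R^k$. For a frame $(p,A)$ and $q\in M$, put
\[
\psi(p,A;q)=\frac{A^+(q-p)}{|A^+(q-p)|}\in\R^k ,
\]
with the value $0$ if the denominator vanishes. Uniformly on compact sets of frames, $|A^+(q-p)|$ is comparable to $|q-p|$ for $q$ near $p$. Write $\psi_{xy}=\psi(p(x),A(x);p(y))$, and define
\[
F_j(x)=\E[\psi_{xy}\mid x]=\int_M\psi(p(x),A(x);q)\,d\beta_x(q),
\]
where $\beta_x$ is the conditional law of $p(y)$ given $x$. We prove three statements about $F_j$, which together are contradictory.

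\smallskip
\noindent\emph{(a) $\Var F_j\to0$.} For a fixed frame and $\gamma\in\Gamma$, the differentiability of $\gamma$ gives
\[
\psi(\gamma(p,A);\gamma q)-\psi(p,A;q)\longrightarrow0\qquad\text{as }q\to p,\ q\neq p .
\]
Now $F_j(xg)$ is the integral of $q\mapsto\psi(g^{-1}(p(x),A(x));g^{-1}q)$ against $g\beta_{xg}$. By Lemma \ref{lem:resample},
\[
\E|F_j(xg)-F_j(x)|\leq2\delta_j+\E\big|\psi\big(g^{-1}(p(x),A(x));g^{-1}p(y)\big)-\psi_{xy}\big| .
\]
The right side tends to zero by \eqref{eq:close}. Since $|F_j|\leq1$, the Poincar\'e inequality on $X$ gives (a).

\smallskip
\noindent\emph{(b) $\E F_j\to0$.} By exchangeability, $2\E F_j=\E(\psi_{xy}+\psi_{yx})$. By \eqref{eq:close}, $\psi_{xy}+\psi_{yx}\to0$ in probability.

\smallskip
\noindent\emph{(c) $\liminf\E|F_j|^2\geq\frac13$.} The points $y$ and $z$ are conditionally independent given $x$. By exchangeability,
\[
3\,\E|F_j|^2=\E\big(\langle\psi_{xy},\psi_{xz}\rangle+\langle\psi_{yx},\psi_{yz}\rangle+\langle\psi_{zx},\psi_{zy}\rangle\big).
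\]
By \eqref{eq:close}, replacing $A(y)^+$ and $A(z)^+$ by $A(x)^+$ changes the right side by $o(1)$. With probability tending to one, the integrand then becomes the sum of the cosines of the angles $\alpha_1,\alpha_2,\alpha_3$ of the possibly flat triangle with distinct vertices $A(x)^+p(x)$, $A(x)^+p(y)$, $A(x)^+p(z)$. This sum equals $1+4\prod_i\sin(\alpha_i/2)\geq1$.

\smallskip
Since $\E|F_j|^2=\Var F_j+|\E F_j|^2$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
By the extension property in Lemma \ref{lem:perm}, we may assume that $M$ is connected and of positive dimension. Suppose that $\Gamma\leq\Diff^1(M)$ contains an expander. By Proposition \ref{prop:atom}, $p$ is a discrete section. By Lemma \ref{lem:discrete}(1), the stabilizer of some point $o\in M$ contains an expander. By Lemma \ref{lem:perm}, so does the kernel of its derivative representation on $T_oM$. By Theorem \ref{thm:T}, this kernel contains an infinite subgroup $\Lambda$ with Property (T). In particular, $\Lambda$ is finitely generated and has finite abelianization.

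Let $O$ be the interior of the fixed point set of $\Lambda$. Then $O\neq M$. If $o\notin O$, put $o'=o$. Otherwise, let $o'$ be a boundary point of $O$, which exists because $M$ is connected. In either case $\Lambda$ fixes $o'$, acts trivially on $T_{o'}M$, and has a nontrivial group of germs at $o'$. Thurston's stability theorem \cite{Thurston} says that a nontrivial finitely generated group of germs of $C^1$ diffeomorphisms tangent to the identity admits a nonzero homomorphism to $\R$. This is a contradiction.
\end{proof}

\section{A proper $\Gamma$-$C^*$-algebra and its Bott element}

In Sections 6 and 7, $\Gamma$ is a countable group that contains no expander. Let $\mathbb A$ and $\mathbb V$ be the spaces of finitely supported real functions on $\Gamma$ with sum $1$ and sum $0$, respectively. Thus $\mathbb A$ is an affine space over $\mathbb V$, and it contains $\Prob(\Gamma)$. A map $F$ from $\Gamma$ to a Hilbert space will be extended linearly to finitely supported functions. From now on, $x$ and $x'$ denote elements of $\Gamma$.

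\subsection{A field of Euclidean norms}

\begin{lem}\label{lem:split}
For each integer $j\geq1$ there is $R_j$ with the following property. For every $\mu\in\mathbb A$, there is a map $F:\Gamma\to\ell^2$ such that
\begin{itemize}
\item[(1)] $\|F(x)\|\leq2$ for all $x$, and $\|F(x)-F(x')\|\leq2^{-j}$ if $d(x,x')\leq j$; and
\item[(2)] the set $\{x\mid\|F(x)-F(\mu)\|<\frac15\}$ has diameter at most $R_j$.
\end{itemize}
\end{lem}
\begin{proof}
Put $L=j2^{j+2}$. If $\|\mu\|_1\geq L+1$, take $F=L^{-1}\operatorname{sign}(\mu)$. Then $F(\mu)=\|\mu\|_1/L$, and the set in (2) is empty.

Otherwise, apply Lemma \ref{lem:decomp} to $|\mu|/\|\mu\|_1$, with $S$ the ball of radius $2L$ and $\epsilon=1/(100(L+1))$. Since $\Gamma$ contains no expander, there is $c>0$ such that every $(S,h)$-expanding measure has an atom of mass at least $c$. By concentration, all but $\epsilon$ of its mass lies within a bounded distance of this atom. Discard this remainder from each expanding piece, and discard $Z$.

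We are left with sets $A_i$ at mutual distances greater than $2L$, whose complement has $|\mu|$-measure at most $\frac1{50}$. Each $A_i$ either satisfies $|\mu|(A_i)\leq\frac1{100}$ or has diameter at most a constant $R$ depending only on $j$.

The functions $\phi_i=\max\{0,1-d(\cdot,A_i)/L\}$ have disjoint supports. Put
\[
F=\Big(\sum_i\phi_i,\ \phi_1,\ \phi_2,\ \dots\Big).
\]
This map is bounded by $\sqrt2$ and is $\sqrt3/L$-Lipschitz, so (1) holds. Let $m_i=\phi_i(\mu)$. Then $|\sum_im_i-1|\leq\frac1{50}$.

Suppose that $\|F(x)-F(\mu)\|<\frac15$. The first coordinate shows that $\phi_i(x)>\frac34$ for some $i$. The other coordinates show that $m_i>\frac12$ and that $|m_{i'}|<\frac15$ for $i'\neq i$. So $i$ does not depend on $x$, and $|\mu|(A_i)\geq m_i-\frac1{50}>\frac1{100}$. Hence (2) holds with $R_j=R+2L$.
\end{proof}

\begin{prop}\label{prop:norms}
There are Euclidean norms $\|\cdot\|_\mu\geq\|\cdot\|_2$ on $\mathbb V$, for $\mu\in\mathbb A$, such that
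\begin{itemize}
\item[(1)] $\|\gamma w\|_{\gamma\mu}=\|w\|_\mu$, and $(\mu,w)\mapsto\|w\|_\mu$ is continuous on finite-dimensional affine subspaces of $\mathbb A\times\mathbb V$;
\item[(2)] $\sup_\mu\|w\|_\mu<\infty$ for every $w\in\mathbb V$; and
\item[(3)] $\inf_\mu\big(\|\mu-\delta_x\|_\mu+\|\mu-\delta_{x'}\|_\mu\big)\to\infty$ as $d(x,x')\to\infty$.
\end{itemize}
\end{prop}
\begin{proof}
Fix $j$. Call a positive semidefinite quadratic form $Q$ on $\mathbb V$ \emph{admissible at $\mu$} if $Q(w)\leq4\|w\|_1^2$ for all $w$, and
\begin{align*}
Q(\delta_x-\delta_{x'})&\leq4^{-j} &&\text{if }d(x,x')\leq j,\\
Q(\mu-\delta_x)+Q(\mu-\delta_{x'})&\geq\tfrac1{100} &&\text{if }d(x,x')>R_j .
\end{align*}
These conditions are convex in $Q$ and compatible with the action of $\Gamma$. If $F$ is given by Lemma \ref{lem:split} for $\mu$, then $\|F(\cdot)\|^2$ is admissible at every $\mu'$ with $\|\mu'-\mu\|_1<\frac1{20}$. A locally finite partition of unity on the metric space $(\mathbb A,\|\cdot\|_1)$ therefore gives a continuous family of forms $Q_\mu$, admissible at $\mu$. The forms
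\[
Q^j_\mu(w)=\sum_{\gamma\in\Gamma}\frac{|\mu(\gamma)|}{\|\mu\|_1}\,Q_{\gamma^{-1}\mu}(\gamma^{-1}w)
\]
are still admissible at $\mu$, and they are equivariant. Put $\|w\|_\mu^2=\|w\|_2^2+\sum_jQ^j_\mu(w)$. The vectors $\delta_x-\delta_{x'}$ span $\mathbb V$, so the series converges uniformly in $\mu$, and locally uniformly for $w$ in a finite-dimensional subspace. This gives (1) and (2). The last admissibility condition gives (3).
\end{proof}

To make room for vector bundles, let $\mathbb W$ be the space of finitely supported real functions on $\Gamma\times\mathbb N$. Put $\widehat{\mathbb A}=\mathbb A\times\mathbb W$ and $\widehat{\mathbb V}=\mathbb V\oplus\mathbb W$, with the norms
\[
\|(w,w')\|^2_{(\mu,\mu')}=\|w\|_\mu^2+\|w'\|_2^2 .
\]
We identify $\mathbb A$ with $\mathbb A\times\{0\}$. Proposition \ref{prop:norms} remains true for these spaces.

\subsection{The algebra}

For $\mu\in\widehat{\mathbb A}$, let $\mathrm{Cliff}_\mu$ be the complex Clifford $C^*$-algebra of $(\widehat{\mathbb V},\|\cdot\|_\mu)$. It is generated by self-adjoint elements $c(w)$, linear in $w$, with $c(w)^2=\|w\|_\mu^2$. We ignore its grading. The group $\Gamma$ acts on the $C^*$-algebra $\prod_\mu\mathrm{Cliff}_\mu$ of bounded families. For $\nu\in\Prob(\Gamma)$ and $f\in C_b(\R)$, write
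\[
f(D_\nu)=\big(f(c(\mu-\nu))\big)_{\mu\in\widehat{\mathbb A}} .
\]

\begin{defn}
For $\Sigma\subseteq\Gamma$, let $\A(\Sigma)$ be the $C^*$-algebra generated by the elements $f(D_\nu)$ with $f\in C_0(\R)$ and $\nu\in\Prob(\Sigma)$. Put $\A=\A(\Gamma)$.
\end{defn}

We have $\gamma f(D_\nu)=f(D_{\gamma\nu})$. By the resolvent identity and Proposition \ref{prop:norms}(2), $f(D_\nu)$ is norm continuous in $\nu$ on each finite simplex for $f\in C_0(\R)$. So $\A$ is a separable $\Gamma$-$C^*$-algebra. Let $\chi(t)=t/\sqrt{1+t^2}$.

\begin{lem}\label{lem:algebra}
The $\Gamma$-$C^*$-algebra $\A$ is proper. For $\nu,\nu'\in\Prob(\Sigma)$, the element $\chi(D_\nu)$ is a multiplier of $\A(\Sigma)$, and $\chi(D_\nu)-\chi(D_{\nu'})\in\A(\Sigma)$. Moreover, $\chi(D_\nu)$ is norm continuous in $\nu$ on each finite simplex.
\end{lem}
\begin{proof}
For even $f$, the element $f(D_\nu)$ is the scalar function $f(\|\mu-\nu\|_\mu)$. These elements, for $f\in C_0(\R)$, generate an invariant central subalgebra $C_0(\Delta)$ of $\A$. By Proposition \ref{prop:norms}(2), for any fixed $\nu\in\Prob(\Sigma)$ they include an approximate unit of $\A(\Sigma)$.

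If $f$ and $f'$ are even and compactly supported, then $f(D_\nu)f'(D_{\gamma\nu'})=0$ for all but finitely many $\gamma$, by Proposition \ref{prop:norms}(2) and (3). Hence $\|a\cdot\gamma a\|\to0$ as $\gamma\to\infty$ for all $a\in C_0(\Delta)$. So $\Gamma$ acts properly on $\Delta$, and $\A$ is proper.

The product of $\chi(D_\nu)$ with each member of the approximate unit lies in $\A(\Sigma)$, so $\chi(D_\nu)$ is a multiplier. On a Euclidean space, the derivative of $w\mapsto w/\sqrt{1+\|w\|^2}$ has norm at most $(1+\|w\|^2)^{-1/2}$. This gives the continuity in $\nu$. It also shows that the norm of $\chi(D_\nu)-\chi(D_{\nu'})$ at $\mu$ tends to zero as $\|\mu-\nu\|_\mu\to\infty$. So this difference is the norm limit of its products with the approximate unit.
\end{proof}

By the lemma, the self-adjoint multiplier $\chi(D_{\delta_e})$ defines the \emph{Bott element}
\[
\mathfrak b\in KK_1^\Gamma(\mathbb C,\A).
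\]

\section{Injectivity of the Bott map}

Let $Y\subseteq\Prob(\Gamma)$ be a Rips complex, that is, the set of probability measures whose supports have diameter at most a given constant. For $y\in Y$ and $r\geq0$, let $\Sigma_r(y)$ be the closed $r$-neighborhood of the support of $y$. Note that $\Sigma_r(y')\supseteq\Sigma_r(y)$ for all $y'$ near $y$. Write $\mathbb V(\Sigma)$ for the space of vectors in $\mathbb V$ supported in $\Sigma$.

\begin{lem}\label{lem:bundle}
For every $r$ there is a $\Gamma$-invariant subbundle $E\subseteq Y\times\widehat{\mathbb V}$ of finite rank such that $E_y\supseteq\mathbb V(\Sigma_r(y))$ for all $y$. Locally on $Y$, its fibers lie in a fixed finite-dimensional subspace. It is isomorphic to the sum of a complex $\Gamma$-bundle and the trivial real line bundle.
\end{lem}
\begin{proof}
By L\"uck--Oliver \cite[Corollary 2.7]{LO}, there is a complex $\Gamma$-bundle over $Y$ whose fiber at each point is a nonzero multiple of the regular representation of the stabilizer.

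Let $y_0\in Y$ have stabilizer $H$. Choose an $H$-invariant open neighborhood $U$ of $y_0$, disjoint from $\gamma U$ for $\gamma\notin H$, over which this bundle is $H$-equivariantly trivial. Shrinking $U$, choose a finite $H$-invariant set $\Sigma$ containing $\Sigma_r(y)$ for all $y\in U$. Over $U$, some multiple $E_U$ of the bundle contains $U\times\mathbb V(\Sigma)$ as an $H$-invariant real direct summand. Compose with the orthogonal projection $\mathbb V\to\mathbb V(\Sigma)$ and with the inclusion, and translate by $\Gamma$. We obtain equivariant bundle maps $\sigma_U:\mathbb V\to E_U$ and $\tau_U:E_U\to\mathbb V$ over $\Gamma U$ such that $\tau_U\sigma_U$ is the identity on $\mathbb V(\Sigma_r(y))$.

Finitely many sets $\Gamma U$ cover $Y$. Choose invariant continuous functions $\phi_U$ supported in them with $\sum\phi_U^2=1$. Put
\[
E'=\R\oplus\bigoplus E_U,\qquad\sigma=0\oplus\bigoplus\phi_U\sigma_U,\qquad\tau=\sum\phi_U\tau_U .
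\]
Then $\tau\sigma$ is the identity on $\mathbb V(\Sigma_r(y))$.

Choose an invariant Euclidean metric on $E'$, and finitely many compactly supported continuous sections $s_i$ whose translates span every fiber. The formula $\iota(v)(\gamma,i)=\langle v,(\gamma s_i)(y)\rangle$, for $v\in E'_y$, defines an equivariant embedding $\iota:E'\to Y\times\mathbb W$. The map $v\mapsto(\tau v,\iota(v-\sigma\tau v))$ is injective, and it sends $\sigma w$ to $(w,0)$ for $w\in\mathbb V(\Sigma_r(y))$. Let $E$ be its image.
\end{proof}

All tensor products below are maximal. Maximal and reduced crossed products agree for proper algebras.

\begin{prop}\label{prop:bott}
For every separable, possibly graded, proper $\Gamma$-$C^*$-algebra $P$, the map
\[
K_*(P\rtimes\Gamma)\longrightarrow K_{*+1}\big((P\otimes\A)\rtimes\Gamma\big)
\]
induced by $\mathfrak b$ is injective.
\end{prop}
\begin{proof}
Every $\Gamma$-compact proper space maps equivariantly to a Rips complex. So $P$ is the closure of an increasing union of invariant ideals, each of which is a $\Gamma$-$C_0(Y)$-algebra for some Rips complex $Y$. By continuity of $K$-theory, we may assume that $P$ is itself a $\Gamma$-$C_0(Y)$-algebra. Put
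\[
\A_r=\big\{a\in C_0(Y,\A)\ \big|\ a(y)\in\A(\Sigma_r(y))\text{ for all }y\big\}.
\]
These $\Gamma$-$C_0(Y)$-algebras increase with $r$, and their union is dense in $C_0(Y,\A)$. Hence
\begin{equation}\label{eq:limit}
K_*\big((P\otimes\A)\rtimes\Gamma\big)=\varinjlim_r K_*\big((P\otimes_{C_0(Y)}\A_r)\rtimes\Gamma\big).
\end{equation}
By Lemma \ref{lem:algebra}, the family $y\mapsto\chi(D_y)$ is an invariant multiplier of $\A_r$. It defines compatible classes
\[
\mathfrak b_r\in\mathcal RKK^\Gamma_1(Y;C_0(Y),\A_r).
\]
Since $\chi(D_y)-\chi(D_{\delta_e})\in\A$ depends continuously on $y$, the inclusion $\A_r\to C_0(Y,\A)$ takes $\mathfrak b_r$ to $1_{C_0(Y)}\otimes\mathfrak b$. By \eqref{eq:limit}, it suffices to find a homomorphism of $\Gamma$-$C_0(Y)$-algebras that takes $\mathfrak b_r$ to an invertible class.

Let $E$ be given by Lemma \ref{lem:bundle}, with the metric $\|\cdot\|_2$. It has odd rank and an equivariant spin$^c$ structure. Let $\mathbb S$ be the spinor bundle and let $c_{\mathbb S}$ be its Clifford multiplication. For $v\in E_y$, let $T_{y,v}\geq1$ be the positive operator on $E_y$ such that $\|T_{y,v}w\|_2=\|w\|_{y+v}$. It depends continuously and equivariantly on $(y,v)$.

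If $\nu\in\Prob(\Sigma_r(y))$, then $y+v-\nu\in E_y$. So for $a\in\A_r$, the value of $a(y)$ at $\mu=y+v$ lies in the Clifford algebra of $(E_y,\|\cdot\|_{y+v})$. This algebra acts on $\mathbb S_y$ by $c(w)\mapsto c_{\mathbb S}(T_{y,v}w)$. We obtain a nondegenerate homomorphism of $\Gamma$-$C_0(Y)$-algebras
\[
\rho:\A_r\longrightarrow C_0(E,\operatorname{End}\mathbb S).
\]
To see that $\rho(a)$ is continuous and vanishes at infinity, approximate $a$ near a point $y_0$ by the constant $a(y_0)$. This reduces the claim to the generators $f(D_\nu)$ with $\nu\in\Prob(\Sigma_r(y_0))$. Their images are $f(c_{\mathbb S}(T_{y,v}(y+v-\nu)))$, for which the claim is clear.

The class $\rho_*(\mathfrak b_r)$ is represented by $\chi(c_{\mathbb S}(T_{y,v}v))$. All operators on the segment from $T_{y,v}$ to $1$ are at least $1$, so this segment gives a homotopy to the cycle $\chi(c_{\mathbb S}(v))$. The latter is the Thom class, which is invertible by Theorem \ref{thm:thom}.
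\end{proof}

\section{The proof of the main theorem}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
The Bott element gives a commutative diagram
\[
\begin{array}{ccc}
KK^\Gamma_*(\underline E\Gamma,B)&\xrightarrow{\ \mathrm{BC}_B\ }&K_*(B\rtimes_{\rm r}\Gamma)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
KK^\Gamma_{*+1}(\underline E\Gamma,B\otimes\A)&\xrightarrow{\ \mathrm{BC}_{B\otimes\A}\ }&K_{*+1}\big((B\otimes\A)\rtimes_{\rm r}\Gamma\big).
\end{array}
\]
The algebra $B\otimes\A$ is proper by Lemma \ref{lem:algebra}, so the bottom map is an isomorphism by Theorem \ref{thm:proper}.

Let $Y$ be a Rips complex. By Theorem \ref{thm:dual} and Proposition \ref{prop:bott}, applied to $P=\mathsf P_Y\otimes B$, the map
\[
KK_*^\Gamma(C_0(Y),B)\longrightarrow KK^\Gamma_{*+1}(C_0(Y),B\otimes\A)
\]
is injective. The left vertical map is the inductive limit of these maps, so it is injective. Hence $\mathrm{BC}_B$ is injective.
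\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The injectivity of $\mathrm{BC}_B$ follows from Theorem \ref{thm:diff} and Proposition \ref{prop:criterion}. The higher index map is the composition of $\mathrm{BC}_{\mathbb C}$ with the map $K_*(B\Gamma)\to K_*^\Gamma(\underline E\Gamma)$, which is rationally injective \cite[\S7]{BCH}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:T}]
By Theorem \ref{thm:T} and Lemma \ref{lem:perm}, $\Gamma$ contains no expander. Apply Proposition \ref{prop:criterion}.
\end{proof}

\section{Appendix on $KK$-theory}

We refer to \cite{Kasparov} for equivariant $KK$-theory, for its version $\mathcal RKK^\Gamma(Y;\cdot,\cdot)$ over a space $Y$, and for descent. A $\Gamma$-$C^*$-algebra is \emph{proper} if it is a $\Gamma$-$C_0(\Delta)$-algebra for some locally compact proper $\Gamma$-space $\Delta$. The group $KK_*^\Gamma(\underline E\Gamma,B)$ is the inductive limit of the groups $KK_*^\Gamma(C_0(Y),B)$ over the Rips complexes $Y$. The assembly map commutes with Kasparov products in $B$. The three results used above are the following.

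\begin{thm}[\cite{GHT,CEM}]\label{thm:proper}
If $B$ is a separable proper $\Gamma$-$C^*$-algebra, then $\mathrm{BC}_B$ is an isomorphism.
\end{thm}

\begin{thm}[Poincar\'e duality, \cite{KS}]\label{thm:dual}
Let $Y$ be a simplicial complex with a proper cocompact action of $\Gamma$. There is a separable nuclear graded proper $\Gamma$-$C^*$-algebra $\mathsf P_Y$, together with isomorphisms
\[
KK_*^\Gamma(C_0(Y),B)\cong K_*\big((\mathsf P_Y\otimes B)\rtimes\Gamma\big)
\]
that commute with Kasparov products in $B$.
\end{thm}

\begin{thm}[Thom isomorphism, \cite{Kasparov,LeGall}]\label{thm:thom}
Let $E$ be a Euclidean $\Gamma$-bundle of odd rank over $Y$, with an equivariant spin$^c$ structure and spinor bundle $\mathbb S$. The multiplier $v\mapsto\chi(c_{\mathbb S}(v))$ defines an invertible class in
\[
\mathcal RKK_1^\Gamma\big(Y;C_0(Y),C_0(E,\operatorname{End}\mathbb S)\big).
\]
\end{thm}

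\section{Groups that do not act on manifolds}

Fisher and Silberman \cite{FS} used the fixed point properties of random groups to construct torsion-free groups with no nontrivial smooth volume-preserving actions on compact manifolds. Theorem \ref{thm:diff} gives an obstruction to faithful actions that requires no invariant volume, no randomness, and only one derivative.

\begin{cor}\label{cor:monster}
Let $(X_n)$ be a sequence of expander graphs, and let $f_n:X_n\to\Gamma$ be uniformly Lipschitz maps to a countable group. For every closed smooth manifold $M$ and every homomorphism $\rho:\Gamma\to\Diff^1(M)$, there is $c>0$ such that each $\rho\circ f_n$ is constant on a set of at least $c|X_n|$ vertices.

In particular, Gromov's monster groups \cite{Gromov,Osajda} embed in $\Diff^1(M)$ for no closed manifold $M$.
\end{cor}
\begin{proof}
The images of the uniform measures under $\rho\circ f_n$ form a concentrated sequence on $\rho(\Gamma)$. By Theorem \ref{thm:diff}, their largest atoms are bounded below. In a monster group, the maps $f_n$ can be chosen so that their fibers have size $o(|X_n|)$.
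\end{proof}

By the work of Sapir \cite{Sapir} and Osajda \cite{Osajda}, there are closed aspherical manifolds whose fundamental groups coarsely contain expanders. By Corollary \ref{cor:monster}, these finitely presented torsion-free groups have no faithful $C^1$ action on any closed manifold.

\end{document}
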